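\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\mathbb F_3}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{\textsc{The Spectral Radii of Finitely Presented Groups}}
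\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine which numbers are spectral radii of finitely presented groups, and give two kinds of transcendental examples:
\begin{itemize}[leftmargin=5mm]
\item The spectral radii of finitely presented groups are exactly the lower semi-computable numbers in $(0,1]$. Each of them occurs for a finitely presented group with decidable Word Problem.
\item Some finitely presented group with decidable Word Problem has non-computable spectral radius for every generating set.
\item The standard spectral radius of $\Z^2*\Z$ is transcendental.
\end{itemize}
We also show that every real number in $(0,1]$ is the spectral radius of a finitely generated group.
\end{abstract}

Let $G$ be a group and $S=S^{-1}$ a finite generating multiset. If $c(n)$ counts the words in $S^n$ representing the identity, the \emph{spectral radius} of $(G,S)$ is
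\[ \rho(G,S)=\frac1{|S|}\limsup_{n\to\infty}\sqrt[n]{c(n)}. \]
By Kesten \cite{Ke}, $|S|\,\rho(G,S)$ is the norm of the adjacency operator of the Cayley graph.

Kassabov and Pak \cite{KP} showed that $\rho$ takes a continuum of values. Bodart and Osin \cite{BO} then constructed a finitely presented group whose spectral radius is transcendental for all $S$; its Word Problem is undecidable. They also gave an infinitely presented example with decidable Word Problem, for one choice of $S$. Recently, Goldbring \cite{Go} found a finitely presented group with decidable Word Problem on whose group ring the reduced norm is not computable. His proof uses a sequence of elements, each of algebraic norm, and does not concern the spectral radius of the group.

A real number is \emph{lower semi-computable} if it is the limit of a computable non-decreasing sequence of rationals. Spectral radii of finitely presented groups have this property \cite[Lemma 1.2]{BO}. We prove that there is no other restriction.

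\begin{mainthm}\label{A}
For $\alpha\in(0,1]$, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\alpha$ is lower semi-computable;
\item $\alpha=\rho(G,S)$ for a finitely presented group $G$;
\item $\alpha=\rho(G,S)$ for a finitely presented group $G$ with decidable Word Problem.
\end{enumerate}
In \textup{(iii)}, one can take $S$ to be a set.
\end{mainthm}

So $1/\pi$, every algebraic number in $(0,1]$ and Chaitin's halting probability all occur. The next result keeps the conclusion of \cite[Theorem A]{BO} for \emph{all} generating sets, and makes the Word Problem decidable.

\begin{mainthm}\label{B}
There is a finitely presented group $G$ with decidable Word Problem such that, for every $S$, the halting problem can be solved using $\rho(G,S)$ as an oracle. In particular, $\rho(G,S)$ is always non-computable and transcendental.
\end{mainthm}

Questions 6.1, 6.2 and 6.3 of \cite{BO} therefore have positive answers (see Remark \ref{radical}). The first of them is also answered by a one-relator group.

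\begin{mainthm}\label{C}
The spectral radius of $\Z^2*\Z=\langle a,b,c\mid[a,b]\rangle$ with respect to $\{a^{\pm1},b^{\pm1},c^{\pm1}\}$ is transcendental.
\end{mainthm}

The main step towards Theorem \ref{A} is an intermediate value theorem in the space of marked groups. It also settles a problem left open in \cite[\S1.3]{KP}.

\begin{maincor}\label{D}
For $r\ge2$, the spectral radii of the quotients of the free group $F_r$, marked by the basis and its inverses, fill the interval $[\sqrt{2r-1}/r,\,1]$. Hence every $\alpha\in(0,1]$ is the spectral radius of a finitely generated group.
\end{maincor}

Through Grigorchuk's cogrowth formula, this is a statement about growth rates of normal subgroups of $F_r$. For subgroups that need not be normal, see \cite{CLWY} and the earlier work cited there.

\medskip
\textbf{Borrowed ideas.} Diagonal products of marked groups are used as in \cite{KP,BZ}. The $\Z/2$-homology covers in \S\ref{s:ivt} come from \cite{AGS}. The cutting arguments on trees adapt \cite{BD,CTWY}. Passing to a close finite quotient at the moment a machine halts appears in \cite{Go}, and our search procedure is a variant of this device. The last step in the proof of Theorem \ref{B} is the argument of \cite[Theorem 2.1]{BO}. That proof also uses two classical tricks: the swindle of algebraic $K$-theory (cf.\ \cite{Wa}) and finite presentation through ascending HNN extensions (cf.\ \cite{BDM}). Steinberg groups over Leavitt algebras are also studied in \cite{Kh}.

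\section{Norms of non-negative matrices}\label{s:norms}

\subsection{Basic properties}
Let $F$ be a free group with a fixed finite basis, and $M$ a $d\times d$ matrix over $\N[F]$. Let $\supp M\subset F$ be the set of elements occurring in $M$. A homomorphism $\phi\colon F\to G$, not necessarily onto, defines a weighted graph on $G\times\{1,\dots,d\}$: each $w$ occurring in $M_{ij}$ gives an edge from $(g,i)$ to $(g\phi(w),j)$, weighted by its coefficient.

We write $\norm M_\phi$ for the norm of the associated operator on $\ell^2$. It only depends on $\ker\phi$. For the trivial homomorphism we write $\norm M_\triv$. This norm is the supremum of $\langle M\xi,\eta\rangle$ over finitely supported non-negative unit vectors, so it can only drop when edges or vertices are removed.

Two homomorphisms are \emph{$n$-close} if their kernels contain the same words of length at most $n$. We write $\phi_i\to\phi$ if, for each $n$, almost all $\phi_i$ are $n$-close to $\phi$.

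\begin{lemma}\label{basic}
Let $\phi\colon F\to G$ and $\phi'\colon F\to G'$ be homomorphisms.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\ker\phi\le\ker\phi'$, then $\norm M_\phi\le\norm M_{\phi'}$. If $G$ is finite, then $\norm M_\phi=\norm M_\triv$.
\item If $\norm M_\phi>\beta$, there is $n$ such that $\norm M_{\psi}>\beta$ for all $\psi$ that are $n$-close to $\phi$. In particular, $\phi_i\to\phi$ implies $\norm M_\phi\le\liminf\norm M_{\phi_i}$.
\item If a finite non-empty $Z\subset G'$ satisfies $|Z\phi'(w)\setminus Z|\le\varepsilon|Z|$ for all $w\in\supp M$, then $\norm M_{(\phi,\phi')}\ge(1-\varepsilon)\norm M_\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Assume both maps are onto. Push vectors forward to $G'$ by taking $\ell^2$-norms along fibres, and apply the Cauchy--Schwarz inequality. For finite $G$, test on vectors that are constant along $G$.

(b) An inequality $\langle M\xi,\eta\rangle>\beta$ involves only a finite part of the graph.

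(c) Test on $\xi\otimes1_Z$ and $\eta\otimes1_Z$.
\end{proof}

\begin{lemma}\label{cut}
Delete a random set of edges from a non-negatively weighted graph, each edge being deleted with probability at most $\varepsilon<1$. If the remaining components always have norm at most $b$, then the graph has norm at most $b/(1-\varepsilon)$.
\end{lemma}
\begin{proof}
The expectation of the remaining operator has norm at most $b$. Entry by entry, it is at least $1-\varepsilon$ times the original operator.
\end{proof}

\subsection{Tree lengths}
\begin{defi}
A function $\ell\colon G\to\N$ is an \emph{$m$-tree length} if there are maps $f_1,\dots,f_m$ from $G$ to the vertex sets of trees such that $\ell(g^{-1}h)=\sum_j d(f_j(g),f_j(h))$ for all $g,h$. A function $\ell$ is \emph{proper} if all the sets $\{\ell\le R\}$ are finite.
\end{defi}
The displacement of a base vertex under an action on a tree is a $1$-tree length. Tree lengths on finitely many groups add up to one on their direct product. An $m$-tree length $\ell$ on $G$ gives the $mN$-tree length $((g_x)_x,\sigma)\mapsto\sum_x\ell(g_x)$ on $G\wr\Sym(N)$.

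\begin{lemma}\label{loc}
Let $\ell$ be an $m$-tree length on $G$, with $\ell(\phi(w))\le C$ for $w\in\supp M$, and let $k>C$. Let $U$ be the set of elements reached from $1$ by steps $\phi(w)^{\pm1}$, $w\in\supp M$, without leaving $\{\ell\le2mk\}$. Let $b$ be the norm of the graph restricted to $U\times\{1,\dots,d\}$. Then
\[ (1-C/k)\norm M_\phi\le b\le\norm M_\phi. \]
\end{lemma}
\begin{proof}
Root the trees and pick $u\in\Z/k$ uniformly. Mark the tree edges joining depth $i$ to depth $i+1$, for $i\equiv u$. Delete an edge of our graph if, for some $j$, the geodesic between the $f_j$-images of its endpoints contains a marked edge. This has probability at most $C/k$. A remaining component has an image of diameter at most $2k$ in each tree, so some left translate of it lies in $U\times\{1,\dots,d\}$. Apply Lemma \ref{cut}.
\end{proof}

\begin{lemma}\label{conv}
Let $\phi_n\to\phi$. Let $\ell_n$ be an $m$-tree length on the target of $\phi_n$, with $m$ fixed, and $\ell$ a proper $\N$-valued function on the target of $\phi$. If $\ell_n(\phi_n(w))\to\ell(\phi(w))$ for all $w\in F$, then $\limsup\norm M_{\phi_n}\le\norm M_\phi$.
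\end{lemma}
\begin{proof}
Let $C$ bound $\ell\circ\phi$ on $\supp M$, and fix $k>C$. The set $U$ defined by $(\phi,\ell)$ is finite. Choose words representing $U$ and its neighbours. For large $n$, these words satisfy the same equalities and have the same lengths under $(\phi_n,\ell_n)$. So the set defined by $(\phi_n,\ell_n)$ is a copy of $U$ carrying the same graph, and Lemma \ref{loc} gives $(1-C/k)\norm M_{\phi_n}\le\norm M_\phi$. Let $k\to\infty$.
\end{proof}

\subsection{Tame groups}
Put $W_N=F_2\wr\Sym(N)$. Call a group \emph{tame} if it embeds in some $W_N$, and a homomorphism tame if its image is. Finitely generated virtually free groups are tame, by the Kaloujnine--Krasner embedding. Tameness is preserved by finite direct products and by wreath products with finite permutation groups.

As an input to an algorithm, a tame homomorphism is given by the images of the basis in some $W_N$. Its kernel is then decidable. Moreover $\norm M_\phi$ is \emph{computable} from $M$ and $\phi$: apply Lemma \ref{loc} to the proper $N$-tree length $\sum_x|g_x|$ on $W_N$.

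\section{An intermediate value theorem}\label{s:ivt}

\begin{thm}\label{ivt}
Let $\phi$ be tame, $n\in\N$, and $\norm M_\phi\le\beta<\beta'\le\norm M_\triv$. Then some tame $\phi'$ is $n$-close to $\phi$ and satisfies $\beta<\norm M_{\phi'}<\beta'$.
\end{thm}

The plan is to approximate $F_2$ by a diagonal product of many almost amenable groups, and then to remove the factors one at a time.

\subsection{Splitting the free group}
\begin{prop}\label{split}
Let $F_2=\langle a,b\rangle$ and $\delta>0$. There are integers $p,m$ and a proper function $\ell\colon F_2\to\N$ with the following property. For each $n$, there are a homomorphism
\[ \theta_n=(\theta_{n,1},\dots,\theta_{n,p})\colon F_2\to P_{n,1}\times\dots\times P_{n,p} \]
to a product of tame groups, and an $m$-tree length $\ell_n$ on this product, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\theta_n\to\mathrm{id}_{F_2}$, and $\ell_n(\theta_n(h))\to\ell(h)$ for all $h\in F_2$;
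\item each $P_{n,i}$ contains a finite non-empty set $Z$ such that $|Z\theta_{n,i}(h)\setminus Z|\le\delta|h||Z|$ for all $h\in F_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\eta\in(0,1)$ and $L\ge1$ such that $\kappa=(1-\eta)^L$ satisfies $2(\eta+\kappa)<\delta(1-\kappa)$.

\smallskip
\emph{A finite graph.} Let $\Lambda_0$ be a finite quotient of $F_2$ in which all non-trivial elements of length at most $L+2$ survive. Let $E_0=\Lambda_0\times\{a,b\}$ be the edge set of its Cayley graph. For $h\in F_2$, let $c(h)\subset E_0$ be the set of edges crossed an odd number of times by the path from $1$ labelled $h$. Together with the projection to $\Lambda_0$, this defines a homomorphism $F_2\to(\Z/2)^{E_0}\rtimes\Lambda_0$. Let $\Lambda$ be its image, and write $\bar h$ for the image of $h$. The function $D(x,y)=|c(x)\triangle c(y)|$ on $\Lambda\times\Lambda$ is left-invariant, and $D(x,x\bar h)=|h|$ when $|h|\le L+2$.

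Let $E=\Lambda\times\{a,b\}$ be the edge set of the Cayley graph of $\Lambda$; the edge $(x,s)$ has \emph{origin} $x$. An ordered pair of edges is \emph{far} if their origins $u,u'$ satisfy $D(u,u')\ge L$. The first and last edges of a reduced path of length $L+2$ always form a far pair.

Let $\gamma_x(h)$, an element of the free group $F(E)$, be the path from $x$ labelled $h$. It is a reduced word when $h$ is, and $\gamma_x(gh)=\gamma_x(g)\gamma_{x\bar g}(h)$.

\smallskip
\emph{The factors.} There is one factor for each far pair $(e,e')$. Write
\[ F(E)=F(E\setminus e)*_{F(E\setminus\{e,e'\})}F(E\setminus e'). \]
Let $\ell_{e,e'}$ be the displacement of the vertex of the Bass--Serre tree fixed by the first factor. Thus $\ell_{e,e'}(g)$ is twice the number of syllables from the second factor in a reduced form of $g$.

Let $B_n$ be the quotient of $F(E)$ by the intersection of the kernels of all homomorphisms to $\Sym(n)$. It is finite. For $E'\subset E$, let $B_n(E')$ be the image of $F(E')$. Put
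\[ V=B_n(E\setminus e)*_{B_n(E\setminus\{e,e'\})}B_n(E\setminus e'), \]
a virtually free group, and let $\pi\colon F(E)\to V$ be the natural map. Our factor is
\[ \theta\colon F_2\to V\wr\Lambda,\qquad \theta(h)=\bigl((\pi\gamma_x(h))_{x\in\Lambda},\,\bar h\bigr). \]
The Bass--Serre tree of $V$ gives a $|\Lambda|$-tree length on $V\wr\Lambda$. Let $\ell_n$ be the sum of these lengths over all far pairs. Neither the number of factors nor the number of trees depends on $n$.

\smallskip
\emph{Proof of \textup{(a)}.} A non-trivial element of $F(E)$ survives in $B_n$ for large $n$, hence also in $V$. So $\theta_n\to\mathrm{id}$. The retractions $F(E)\to F(E')$ descend to $B_n$, so an element outside $F(E')$ lies outside $B_n(E')$ for large $n$. Hence a given reduced form in $F(E)$ stays reduced in $V$ for large $n$, and
\[ \ell_n(\theta_n(h))\longrightarrow\ell(h):=\sum_{(e,e')\text{ far}}\ \sum_{x\in\Lambda}\ell_{e,e'}(\gamma_x(h)). \]
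If $|h|\ge j(L+2)$, then $\gamma_1(h)$ contains $j$ disjoint blocks of $L+2$ letters. At least $j/|E|^2$ of them begin with $e^{\pm1}$ and end with $e'^{\pm1}$, for one and the same far pair. The initial letters of these blocks lie in different syllables, so $\ell(h)\ge2j/|E|^2$. Thus $\ell$ is proper.

\smallskip
\emph{Proof of \textup{(b)}.} Fix a far pair with origins $u,u'$, and put $w=u^{-1}u'$. For $Y\subset\Lambda$, let $\partial Y$ be the set of $(y,s)\in Y\times\{a,b\}$ with $y\bar s\notin Y$. We first find a non-empty connected $Y$ such that
\begin{equation}\label{Y}
Y\cap Yw=\emptyset\qquad\text{and}\qquad|\partial Y|\le\delta|Y|.
\end{equation}
Let $J\subset E_0$ contain each edge independently with probability $\eta$. Call $y\in\Lambda$ \emph{bad} if $c(y)\cap J=c(yw)\cap J$. As $D(y,yw)\ge L$, this has probability at most $\kappa$. Partition the other vertices according to the value of $c(y)\cap J$. Every class satisfies $Y\cap Yw=\emptyset$.

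An edge $(y,s)$ lies in some $\partial Y$ only if it projects into $J$ or $y\bar s$ is bad. So the expectation of $\sum_Y|\partial Y|$ is at most $2(\eta+\kappa)|\Lambda|$, while that of $\sum_Y|Y|$ is at least $(1-\kappa)|\Lambda|$. Hence, for some $J$, some class satisfies \eqref{Y}. So does one of its connected components.

Fix $g$ with $\bar g\in Y$. Let $Z$ be the set of all $\theta(gh)$ such that the path from $\bar g$ labelled $h$ stays in $Y$. For such $h$, the path $\gamma_{x\bar g}(h)$ stays in $xY$. By \eqref{Y}, the set $xY$ misses $u$ or $u'$, so this path misses $e$ or $e'$. Its image under $\pi$ therefore lies in one of the two finite vertex groups of $V$. This holds for each $x$, so $Z$ is finite.

The projection $Z\to Y$ is a covering of connected graphs, and $z\theta(s)\in Z$ exactly when the projection of $z\theta(s)$ lies in $Y$. Hence $|Z\theta(s)\setminus Z|\le\delta|Z|$ for $s=a,b$. The triangle inequality gives (b).
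\end{proof}

\subsection{Proof of Theorem \ref{ivt}}
We may assume $\phi\colon F\to W_N$. For $\theta\colon F_2\to P$, let $\phi^\theta\colon F\to P\wr\Sym(N)$ be obtained by applying $\theta$ in each coordinate. Let $C$ bound the length $\sum_x|g_x|$ of $\phi(w)$ for $w\in\supp M$. Choose $\delta>0$ with $(1-C\delta)\beta'>\beta$, and apply Proposition \ref{split}.

By part (a) and Lemma \ref{conv}, we can fix $j$ with $\norm M_{\phi^{\theta_j}}<\beta'$. By residual finiteness, there is a homomorphism $\omega$ from $F_2$ to a finite group such that $\phi^\omega$ is $n$-close to $\phi$. Put
\[ \phi_i=\phi^{(\omega,\theta_{j,1},\dots,\theta_{j,i})}\qquad(0\le i\le p). \]
These maps are tame. They are $n$-close to $\phi$, since $\ker\phi\le\ker\phi_i\le\ker\phi^\omega$. Lemma \ref{basic}(a) gives $\norm M_{\phi_0}=\norm M_\triv\ge\beta'$ and $\norm M_{\phi_p}<\beta'$.

The map $\phi_i$ has the same kernel as $(\phi_{i-1},\phi^{\theta_{j,i}})$. Lemma \ref{basic}(c), applied to the set $Z^N\times\Sym(N)$ with $Z$ as in part (b), gives
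\[ \norm M_{\phi_i}\ge(1-C\delta)\norm M_{\phi_{i-1}}. \]
So the first $\phi_i$ of norm less than $\beta'$ has norm greater than $\beta$. \qed

\subsection{Proof of Corollary \ref{D}}
Let $M\in\N[F_r]$ be the sum of the basis elements and their inverses. All its norms lie in $[2\sqrt{2r-1},2r]$, and the left endpoint is attained by an embedding $\phi_0\colon F_r\to F_2$ \cite{Ke}. Given any other $\lambda$ in this interval, choose $2\sqrt{2r-1}<\beta_1<\beta_2<\cdots$ converging to $\lambda$.

Theorem \ref{ivt} inductively gives tame maps $\phi_i$ with $\beta_i<\norm M_{\phi_i}<\beta_{i+1}$, each as close to the previous one as we like. By Lemma \ref{basic}(b), we can arrange that they converge to some $\phi$ with $\norm M_\phi>\beta_i$ for all $i$. The same lemma gives $\norm M_\phi\le\lambda$. \qed

\section{Localising the norm near a subgroup}\label{s:local}

To prove Theorem \ref{A}, we will embed a group built as in \S\ref{s:ivt} into a finitely presented group $\Gamma$. We have no control on the spectral radius of $\Gamma$. This section shows that, after one more amalgamation, only a bounded neighbourhood of the subgroup matters.

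\subsection{The amalgam}
Let $\Gamma$ be generated by a finite symmetric set $A$, and let $Q=\langle s_1,\dots,s_r\rangle\le\Gamma$. Fix an odd integer $q>|A|$, and let $T$ be the free group on $t_1,\dots,t_k$, where $2k-1=q^2$. Put
\[ G=\Gamma*_Q(Q\times T)=\langle\Gamma,t_1,\dots,t_k\mid[t_i,s_j]=1\rangle,\qquad S=A\sqcup\{s_j^{\pm1}\}\sqcup\{t_i^{\pm1}\}. \]
We speak of $A$-edges, $s$-edges and $t$-edges in the Cayley graph of $(G,S)$. Let $d$ be its metric and $\Delta$ its adjacency operator. We write $P_X$ for the projection onto $\ell^2(X)$, and $\Delta|_X=P_X\Delta P_X$.

The adjacency operator $\Delta_T$ of $T$ has norm $2q$. In fact,
\begin{equation}\label{hardy}
\bigl\|\Delta_T+|A|\,P_{\{1\}}\bigr\|\le2q.
\end{equation}
This is the Schur test for the function $f\mapsto q^{-|f|}$, since $(q^2+1)/q+|A|\le2q$.

Let $\cB\subset G$ consist of $Q$ and of the elements whose reduced form in the amalgam begins with a syllable from $\Gamma\setminus Q$. Then $Q\cB=\cB$, and every element of $G$ is uniquely a product $fg$ with $f\in T$ and $g\in\cB$. For $g\in\cB$ and $x\in S$ we have $gx\in\cB$, except when $g\in Q$ and $x=t_i^{\pm1}$; in that case $gx=xg$. So, on $\ell^2(G)=\ell^2(T)\otimes\ell^2(\cB)$,
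\begin{equation}\label{tensor}
\Delta=\Delta_T\otimes P_Q+1\otimes\Delta|_{\cB}.
\end{equation}
Define
\[ \cB_R=\{g\in\cB: d(g,Q)\le R\},\qquad M_R=2q\,P_Q+\Delta|_{\cB_R}. \]
The set $\cB_R$ is a finite union of cosets $Qg_i$, with $g_1=1$. Hence $M_R$ is given by a finite matrix over $\N[Q]$. Its $(i,j)$ entry is the sum of those $g_ixg_j^{-1}$, $x\in S$, that lie in $Q$, plus $2q$ if $i=j=1$.

\subsection{The estimate}
\begin{prop}\label{local}
For $m\ge3$, we have $(1-2/m)\norm\Delta\le\norm{M_{m^2}}\le\norm\Delta$.
\end{prop}
\begin{proof}
Put $R=m^2$. For the right inequality, test \eqref{tensor} on product vectors. For the left one, let $X=\{g:d(g,\Gamma)\le R\}$.

\smallskip
\emph{Step 1: $(1-2/m)\norm\Delta\le\norm{\Delta|_X}$.} The cosets $g\Gamma$ are the vertices of the Bass--Serre tree of the HNN presentation of $G$. Root this tree at $\Gamma$. Only $t$-edges change the coset, and they move it to an adjacent one.

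Pick $u\in\Z/m$ and $\varrho\in\{1,\dots,R\}$ uniformly. Delete the $t$-edges joining depth $i$ to depth $i+1$, for $i\equiv u$. Next, consider an edge with endpoints $g,g'$, where $g\Gamma$ is not deeper than $g'\Gamma$. Delete it if $\{d(g,v),d(g',v)\}=\{\varrho-1,\varrho\}$ for one of the first $m$ cosets $v$ on the path from $g\Gamma$ to the root, counting $g\Gamma$ itself. Each edge is deleted with probability at most $1/m+m/R=2/m$.

A remaining component $Y$ projects to a subtree with a top vertex $v$ and at most $m$ levels. So $v$ was tested for every edge of $Y$. Since $Y$ meets $v$, we get $d(\cdot,v)<\varrho$ on $Y$. Thus a translate of $Y$ lies in $X$, and Lemma \ref{cut} applies.

\smallskip
\emph{Step 2: $\norm{\Delta|_X}\le\norm{M_R}$.} All operators here are symmetric with non-negative entries, so their norms are the tops of their spectra. Let $\Delta'$ be obtained by deleting the $A$-edges inside $\Gamma$. As quadratic forms, $\Delta\le\Delta'+|A|P_\Gamma$.

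By Britton's lemma, a path leaving $\Gamma$ at a coset $\gamma Q$ can only come back at $\gamma Q$. So the components of the graph of $\Delta'$ correspond to the cosets $\gamma Q\subset\Gamma$, and $\Gamma$ permutes them transitively. A point of $X$ in the component of $Q$ is at distance at most $R$ from $Q$. It therefore lies in $T\cB_R$, because the map $fg\mapsto g$ from $G$ to $\cB$ is $1$-Lipschitz. Using \eqref{tensor} and \eqref{hardy}, we obtain
\[ \norm{\Delta|_X}\le\bigl\|(\Delta_T+|A|P_{\{1\}})\otimes P_Q+1\otimes\Delta|_{\cB_R}\bigr\|\le\norm{M_R}.\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{A}}

Clearly (iii) implies (ii), and (ii) implies (i) by \cite[Lemma 1.2]{BO}. We prove that (i) implies (iii).

\subsection{Groups steered by programs}
A \emph{request} of rank $r$ is a triple $(M,\beta,\beta')$, where $M$ is a square matrix over $\N[F_r]$ and $\beta<\beta'\le\norm M_\triv$ are rational. This condition is decidable.

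\begin{lemma}\label{answer}
There is an algorithm with
\begin{itemize}[leftmargin=20mm]
\item[\textup{Input:}] A tame $\phi$, a request $(M,\beta,\beta')$ and $n\in\N$.
\item[\textup{Output:}] A tame $\phi'$ that is $n$-close to $\phi$, and an integer $n'>n$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\norm M_\psi>\beta$ for all $\psi$ that are $n'$-close to $\phi'$;
\item $\phi'=\phi$ or $\norm M_{\phi'}<\beta'$.
\end{enumerate}
\end{itemize}
\end{lemma}
\begin{proof}
Norms of tame homomorphisms are computable. Search in parallel for a proof that $\norm M_\phi>\beta$, in which case we put $\phi'=\phi$, and for a map $\phi'$ as in Theorem \ref{ivt}. By that theorem, one search succeeds. Then find finitely supported rational vectors witnessing $\norm M_{\phi'}>\beta$, and read off $n'$ from their supports.
\end{proof}

Let $e$ be a pair consisting of an integer $r\ge2$ and a program printing a finite or infinite list of strings. Start with a fixed embedding $\phi_0\colon F_r\to F_2$ and $n_0=2$. If the program finishes printing a request of rank $r$ at its $i$-th step, let $(\phi_i,n_i)$ be the output of Lemma \ref{answer} on $\phi_{i-1}$, this request and $n_{i-1}$. Otherwise put $\phi_i=\phi_{i-1}$ and $n_i=n_{i-1}+1$.

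The maps $\phi_i$ converge to an epimorphism $\psi_e\colon F_r\to Q_e$, which is $n_i$-close to $\phi_i$ for each $i$. Since $n_i\ge i$, the Word Problem of $Q_e$ is decidable uniformly in $e$, whatever the program does.

\begin{lemma}\label{univ}
There are a finitely presented group $\Gamma$ with decidable Word Problem and embeddings $Q_e\to\Gamma$ such that, uniformly in $e$, the embedding is computable and membership in its image is decidable.
\end{lemma}
\begin{proof}
Let $P=\bigoplus_eQ_e$. List the generators of all the $Q_e$ as $p_1,p_2,\dots$, and put $p_0=1$. Following Higman, Neumann and Neumann, consider
\[ \Gamma_0=\bigl\langle P*F(x,y),\,z\ \big|\ z^{-1}(x^{-i}yx^i)z=p_i\,y^{-i}xy^i\ \ (i\ge0)\bigr\rangle=\langle x,y,z\rangle. \]
The retraction onto $F(x,y)$ is injective on both associated subgroups. Using it, one can decide membership in them and compute the isomorphism between them. So Britton's lemma solves the Word Problem of $\Gamma_0$, and the membership problem for each $Q_e$, uniformly in $e$.

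Birget, Olshanskii, Rips and Sapir \cite{BORS} proved the following. If the Word Problem of a finitely generated group is solvable in time $f(n)$, with $f^4$ superadditive, then the group embeds quasi-isometrically in a finitely presented group with an isoperimetric function equivalent to $n^2f(n^2)^4$. Apply this to $\Gamma_0$, with a computable $f$. The overgroup $\Gamma$ has decidable Word Problem. Membership in $\Gamma_0$ is decidable because $\Gamma_0$ is undistorted.
\end{proof}

Replacing $\Gamma$ by $\Gamma*\Z$, we can choose a finite symmetric generating set $A$ that is disjoint from all the $Q_e$. Fix $A$, $q$ and $k$ as in \S\ref{s:local}; they do not depend on $e$. Let $(G_e,S_e)$ be the marked group built there from $Q_e\le\Gamma$. Then $G_e$ is finitely presented, and $S_e$ is a set with $2r+2k+|A|$ elements.

By Lemma \ref{univ}, reduced forms in $G_e$ are computable uniformly in $e$. So $G_e$ has decidable Word Problem, and we can compute the matrices $M_R$. Choose the representatives $g_i$ in ShortLex order, and replace each element of $Q_e$ in $M_R$ by its ShortLex-first preimage in $F_r$. This gives matrices $M_{e,R}$ over $\N[F_r]$, computable from $(e,R)$, such that:
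\begin{itemize}
\item $\norm{M_{e,R}}_{\psi_e}=\norm{M_R}$;
\item $M_{e,R}$ is a principal submatrix of $M_{e,R+1}$;
\item $\norm{M_{e,R}}_\triv\ge2r$, as one sees from the $(1,1)$ entry.
\end{itemize}

\subsection{A fixed point}
Let $\alpha$ be lower semi-computable. Since $\Z$ has spectral radius $1$, assume $0<\alpha<1$. Choose $r$ so large that $\lambda=\alpha\,(2r+2k+|A|)$ satisfies
\begin{equation}\label{window}
2\sqrt{2r-1}+2k+|A|<\lambda\le2r.
\end{equation}
Let $(\lambda_m)$ be a computable non-decreasing sequence of positive rationals converging to $\lambda$. By Kleene's recursion theorem, there is a pair $e$, with first entry $r$, whose program prints exactly the requests
\[ \Bigl(M_{e,m^2},\ \bigl(1-\tfrac3m\bigr)\lambda_m,\ \bigl(1-\tfrac2m\bigr)\lambda_m\Bigr),\qquad m=4,5,\dots \]
There is no circularity here, since $(e,R)\mapsto M_{e,R}$ is a total computable function.

Write $\psi=\psi_e$ and $M^{(m)}=M_{e,m^2}$, and let $\Delta$ be the adjacency operator of $(G_e,S_e)$. We show that $\norm\Delta=\lambda$, that is, $\rho(G_e,S_e)=\alpha$.

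Proposition \ref{local} and Lemma \ref{answer}(a) give $\norm\Delta\ge\norm{M^{(m)}}_\psi>(1-3/m)\lambda_m$ for all $m$. So $\norm\Delta\ge\lambda$. For the converse, call $m$ \emph{active} if the $m$-th request changes the current homomorphism, and let $\chi_m$ be the new one. Then $\norm{M^{(m)}}_{\chi_m}<(1-2/m)\lambda$.
\begin{itemize}
\item If no $m$ is active, then $Q_e$ is free. The triangle inequality and \eqref{window} give $\norm\Delta<\lambda$.
\item If there is a last active $m$, then $\ker\psi=\ker\chi_m$. Proposition \ref{local} gives $\norm\Delta<\lambda$.
\item Otherwise $\chi_j\to\psi$ as $j\to\infty$ through active indices. For fixed $m$, Lemma \ref{basic}(b) gives
\[ \norm{M^{(m)}}_\psi\le\liminf_j\norm{M^{(m)}}_{\chi_j}\le\liminf_j\norm{M^{(j)}}_{\chi_j}\le\lambda. \]
Letting $m\to\infty$ in Proposition \ref{local}, we get $\norm\Delta\le\lambda$.
\end{itemize}
So only the last case occurs, and $\norm\Delta=\lambda$. \qed

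\section{Proof of Theorem \ref{B}}

To treat all generating sets at once, we use normal subgroups and the following result.

\begin{thm}[Kesten \cite{Ke}]\label{kesten}
If $N$ is normal in $G$, then $\rho(G,S)\le\rho(G/N,S)$, with equality if and only if $N$ is amenable.
\end{thm}

In this section, algebras are associative and unital over $\kk$. As the field is finite, an algorithm for the Word Problem of an algebra also decides linear dependence. Hence finite presentability and decidability of the Word Problem both pass to tensor products. Let $E_n(R)$ be the group generated by the elementary matrices $e_{ij}(r)$.

\begin{thm}\label{embed}
Let $\cA$ be a finitely presented algebra with decidable Word Problem. Then $E_3(\cA)$ embeds in a finitely presented group $G$ with decidable Word Problem, in such a way that $e_{12}(w)$ has nilpotent normal closure whenever $w$ generates a nilpotent ideal.
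\end{thm}

\subsection{Two lemmas on the Leavitt algebra}
The Leavitt algebra is
\[ L=\kk\langle x_0,x_1,y_0,y_1\mid y_ix_j=\delta_{ij},\ x_0y_0+x_1y_1=1\rangle. \]
The rules $y_ix_j\to\delta_{ij}$ and $x_1y_1\to1-x_0y_0$ are terminating and confluent, so $L$ is non-zero and has decidable Word Problem. Also $L\cong L^2$ as right modules, so $\Mat_n(L)\cong L$ for all $n$.

\begin{lemma}\label{selfemb}
There is a non-zero finitely presented algebra $C$ with decidable Word Problem and a unital embedding $C\otimes L\to C$.
\end{lemma}
\begin{proof}
Let Thompson's group $\mathsf F$ act on the set $X$ of dyadic rationals in $(0,1)$. It is finitely presented and has decidable Word Problem. It acts transitively on increasing pairs, and the stabiliser of $1/2$ is isomorphic to $\mathsf F\times\mathsf F$ \cite{CFP}.

Let $C$ be the crossed product $\bigl(\bigotimes_{x\in X}L_x\bigr)\rtimes\mathsf F$, where the $L_x$ are copies of $L$. Its Word Problem is decidable. As for permutational wreath products \cite{Co}, it is presented by $\mathsf F$, $L_{1/2}$ and finitely many further relations. These say that $L_{1/2}$ commutes with the stabiliser of $1/2$, and with $fL_{1/2}f^{-1}$ for one $f$ such that $f(1/2)>1/2$.

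The map $x\mapsto x/2$ induces an embedding $C\to C$, where elements of $\mathsf F$ are extended by the identity on $[1/2,1]$. Send the extra factor $L$ to $L_{3/4}$.
\end{proof}

Let $\St_n(R)$ be the Steinberg group, with generators $x_{ij}(r)$ mapping to $e_{ij}(r)$. We use three facts.
\begin{itemize}
\item If $R$ is a finitely presented ring and $n\ge4$, then $\St_n(R)$ is finitely presented \cite{KM}.
\item For $n\ge3$, the group $\St_n(R)$ is perfect, and the kernel of $\St_n(R)\to E_n(R)$ has central image in $\St_{n+1}(R)$ \cite[proof of Theorem 5.1]{Mi}.
\item If $c\in GL_n(R)$, then $\diag(c,c^{-1})\in E_{2n}(R)$ (Whitehead's lemma).
\end{itemize}

\begin{lemma}\label{lift}
For every algebra $R$, the assignment $e_{ij}(r)\mapsto x_{i+3,j+3}(r\otimes1)$ defines a homomorphism $E_3(R)\to\St_{19}(R\otimes L)$.
\end{lemma}
\begin{proof}
Let $\iota,\iota'\colon\St_3(R)\to\St_{19}(R\otimes L)$ be the natural maps using the indices $\{1,2,3\}$ and $\{4,5,6\}$. Their images commute, so $z\mapsto\iota(z)\iota'(z)$ is a homomorphism. Consider the following $9\times9$ matrices, made of scalar $3\times3$ blocks:
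\[ c=\begin{pmatrix}y_0&0&0\\y_1&0&0\\0&x_0&x_1\end{pmatrix},\qquad c^{-1}=\begin{pmatrix}x_0&x_1&0\\0&0&y_0\\0&0&y_1\end{pmatrix}. \]
For $g\in E_3(R)$, we have $c\diag(g,1,1)c^{-1}=\diag(g,g,1)$. Let $\tilde c$ be a lift of $\diag(c,c^{-1})$ to $\St_{18}(R\otimes L)$. In $\St_{19}(R\otimes L)$, the homomorphisms $\tilde c\,\iota\,\tilde c^{-1}$ and $\iota\cdot\iota'$ agree modulo the centre. As $\St_3(R)$ is perfect, they are equal.

If $z$ is trivial in $E_3(R)$, then $\iota(z)$ is central. So $\iota(z)=\iota(z)\iota'(z)$, and $\iota'(z)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{embed}}
Put $R=\cA\otimes C$, $E=E_3(R)$ and $P=\St_{19}(R\otimes L)$. Then $P$ is finitely presented, while $E$ is finitely generated, has decidable Word Problem and contains $E_3(\cA)$. Let $\sigma\colon E\to P$ be given by Lemma \ref{lift}.

Lemma \ref{selfemb} provides a unital embedding
\[ \psi\colon\Mat_{19}(R\otimes L)\cong\cA\otimes C\otimes L\longrightarrow R \]
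that is the identity on the factor $\cA$. For $p\in P$ with matrix $\bar p$, put $\kappa(p)=\diag(\psi(\bar p),1,1)$. This lies in $E$. Indeed, $\psi$ sends an elementary matrix to an element $1+uv$ with $vu=0$, and then
\[ \diag(1+uv,1,1)=e_{12}(u)\,e_{21}(v)\,e_{12}(-u)\,e_{21}(-v). \]
The endomorphism $\theta=\kappa\sigma$ of $E$ is injective, as $\psi$ is. Let
\[ G=\langle E,\tau\mid\tau g\tau^{-1}=\theta(g)\rangle,\qquad G'=\langle P,\tau\mid\tau p\tau^{-1}=\sigma\kappa(p)\rangle. \]
The maps $\sigma$ and $\kappa$ extend to homomorphisms $G\to G'$ and $G'\to G$ fixing $\tau$. Both composites are conjugation by $\tau$. So $G\cong G'$, which is finitely presented. Every word in $G$ can be rewritten as $\tau^{-i}g\tau^j$ with $i,j\ge0$ and $g\in E$. It is trivial exactly when $i=j$ and $g=1$, so the Word Problem is decidable.

Finally, let $I$ be a nilpotent ideal of $\cA$, and let $E(I)$ consist of the matrices in $E$ congruent to $1$ modulo $I\otimes C$. This normal subgroup of $E$ is nilpotent, and $\theta(E(I))\le E(I)$. So the increasing union $\bigcup_{i\ge0}\tau^{-i}E(I)\tau^i$ is a normal subgroup of $G$, nilpotent of the same class. It contains $e_{12}(w)$ for all $w\in I$. \qed

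\subsection{The example}
Let $H_0$ be a finitely presented group whose Word Problem is Turing equivalent to the halting problem, and let $H=H_0*\langle z\rangle$. Take a finite monoid presentation of $H$, with relations of the form $v=1$. Let $\cA$ be the algebra with the same generators, an extra central generator $t$, and the relations $v=t^{|v|}$. It is graded, with finite-dimensional components, so its Word Problem is decidable. Let $G$ be given by Theorem \ref{embed}.

For a word $u_0$ in the generators of $H_0$, let $u$ be the word $[u_0,z]$, and put
\[ w=t\,(u-t^{|u|})\in\cA,\qquad g=e_{12}(w)\in G. \]

\textbf{Claim.} \emph{The normal closure of $g$ is amenable if and only if $u_0=1$ in $H_0$.}

\begin{proof}
Suppose $u_0=1$. Choose a derivation from $u$ to the empty word, through words $u'$ of length at most $n$. The element $t^{n-|u'|}u'$ of $\cA$ does not change along it, so $t^nw=0$. The ideal $I$ generated by $w$ lies in $t\cA$, hence $I^{n+1}\subset t^nI=0$. So the normal closure of $g$ is nilpotent.

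Suppose $u_0\ne1$. Then $u$ has infinite order in $H$. The map $\cA\to\kk[H]$ with $t\mapsto1$ sends $w$ to $u-1$, so $w$ is transcendental over $\kk$. The normal closure of $g$ contains $e_{12}(w)$ and $e_{21}(w)$. An alternating product of $n$ non-trivial powers of these matrices has an entry of degree $n$ in $w$. So they generate the non-amenable group $\Z/3*\Z/3$.
\end{proof}

Fix any $S$, and suppose an oracle provides arbitrarily precise approximations of $\rho(G,S)$. Given $u_0$, compute a word representing $g$, and run two searches. The first looks for a derivation of $u_0=1$ in $H_0$. The second computes lower bounds converging to $\rho(G/\langle\!\langle g\rangle\!\rangle,S)$, using \cite[Lemma 1.2]{BO}, and stops when one of them is seen to exceed $\rho(G,S)$. By the claim and Theorem \ref{kesten}, exactly one search stops. This solves the Word Problem of $H_0$, hence the halting problem. Since algebraic numbers are computable, Theorem \ref{B} follows. \qed

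\begin{rem}\label{radical}
By the claim, the quotient of $G$ by its amenable radical has undecidable Word Problem. This answers \cite[Question 6.3]{BO} with a finitely presented group.
\end{rem}

\section{Proof of Theorem \ref{C}}

For $0<k<1$, let $K(k)$ and $E(k)$ be the complete elliptic integrals of modulus $k$. Put $x=2K/\pi$ and $y=2E/\pi$. The following theorem is due to Chudnovsky \cite{Ch}; we recall how it follows from a theorem of Nesterenko.

\begin{thm}\label{chud}
For every $0<k<1$, the field $\Q(k,x,y)$ has transcendence degree at least $2$.
\end{thm}
\begin{proof}
For $0<|q|<1$, at least three of $q,E_2(q),E_4(q),E_6(q)$ are algebraically independent, where the $E_i$ are the normalised Eisenstein series \cite{Ne}. At $q=\exp(-2\pi K(\sqrt{1-k^2})/K(k))$, Ramanujan's formulas \cite[Chapter 17]{Be} give
\begin{gather*}
E_2=3xy-(2-k^2)x^2,\qquad E_4=(1-k^2+k^4)x^4,\\
E_6=(1+k^2)(1-2k^2)(1-k^2/2)x^6.\qedhere
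\end{gather*}
\end{proof}

For a marked group, put $g(z)=\sum_nc(n)z^n$, and define $\Phi$ by $g(z)=\Phi(zg(z))$. If the random walk is recurrent, $\Phi$ is defined on $(0,\infty)$. For a free product of two such groups, marked by the union of the generating sets, we have \cite[Theorems 9.19 and 9.22]{Wo}
\[ |S|\,\rho(G,S)=\inf_{t>0}\frac{\Phi_1(t)+\Phi_2(t)-1}t. \]
For $\Z$, we have $\Phi(t)=\sqrt{1+4t^2}$. For $\Z^2$, we have $c(2n)=\binom{2n}n^2$, so $g(k/4)=x$. Thus $t=kx/4$ and $\Phi(t)/t=4/k$. Legendre's formula for $dK/dk$ gives $dt/dk=y/(4(1-k^2))$. Therefore
\[ 6\rho=\inf_{t>0}\Bigl(\frac4k+u(t)\Bigr),\qquad\text{where}\quad u(t)=\frac{\sqrt{1+4t^2}-1}t. \]
The function to be minimised tends to $\infty$ as $t\to0$, and to $6$ as $t\to\infty$. As $\Z^2*\Z$ is not amenable, $6\rho<6$. So the infimum is attained at a critical point $t$, where
\[ \frac4k=6\rho-u(t),\qquad x=\frac{4t}k,\qquad u'(t)=\frac{16(1-k^2)}{k^2y}. \]
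If $\rho$ were algebraic, these equations would show in turn that $k$, $x$ and $y$ are algebraic over $\Q(t)$. This contradicts Theorem \ref{chud}. \qed

\section{Further remarks}

\subsection{Hyperbolic groups}
Sarnak's question on the surface group of genus two (see \cite[\S1.3]{KP}) is not answered here. Indeed, we obtain no hyperbolic example at all.

\begin{question}
Is there a hyperbolic group with transcendental spectral radius?
\end{question}

\subsection{Other parameters}
Growth rates and asymptotic entropies of finitely presented groups are upper semi-computable \cite[\S3]{BO}. Our proofs do not carry over to them, because Lemma \ref{basic}(c) and the equality case of Theorem \ref{kesten} are specific to the spectral radius.

\begin{question}
Is every upper semi-computable number $\omega\ge1$ the growth rate of a finitely presented group? Does the analogous statement hold for the asymptotic entropy?
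\end{question}

\end{document}
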